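\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{A Kurosh type theorem for ultrapowers of type $\mathrm{II}_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}
\newcommand{\II}{\mathrm{II}_1}
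\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\begin{abstract}
We show that Kurosh type rigidity survives the passage to ultrapowers.
If two free products of type $\II$ factors with property $(\G)$ have
isomorphic ultrapowers, then they have the same number of non-injective
free factors. When this number is finite, the ultrapowers of these free
factors are matched by unitary conjugacy. In particular, the free powers
of $L\F_2\vt R$, which Ozawa proved to be non-isomorphic, are not even
elementarily equivalent. We also treat non-prime free factors without
property $(\G)$, such as $L\F_2\vt L\F_2$.
\end{abstract}
\maketitle

\section{Introduction}
By Kurosh's theorem, the freely indecomposable non-cyclic factors in a
free product decomposition of a group are unique up to conjugacy.
Ozawa \cite{ozawa} found the first analogue for type $\II$ factors.
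He showed that an injective type $\II$ subfactor of a free product of
semiexact factors is conjugate into a free factor as soon as its relative
commutant is a non-injective factor. From this he deduced uniqueness of
non-prime non-injective free factors. Exactness was removed and further
classes were treated in \cite{ipp}\cite{l2}\cite{ch}. Houdayer and Ueda
\cite{hu} unified these results; their class contains every non-injective
factor which is non-prime or has property $(\G)$. See \cite{dk}\cite{ty}
for later work, and \cite{ma} for non-separable free factors.

All these theorems start from an isomorphism between the two free products.
A far weaker relation is \emph{elementary equivalence}, which holds when
$M^\omega\cong N^\omega$ for some ultrafilter $\omega$. It does not
preserve injectivity, and each of its classes contains uncountably many
separable type $\II$ factors \cite{fhs}. Central sequences distinguish
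continuum many classes \cite{bci}, but they do not help with free products,
which are full. Recently Peterson \cite{peterson} brought
deformation/rigidity theory to this problem. He proved Bass--Serre rigidity
in ultraproducts for asymptotically commutative free factors that contain a
property (T) subfactor with factorial relative commutant. As a result, the
free powers of an infinite tensor power of a property (T) factor are
pairwise elementarily inequivalent. Ozawa's examples contain no type $\II$
subfactor with property (T).

Our main result (Theorem \ref{thm:main} and Corollary \ref{cor:main}) is a
Kurosh type theorem for elementary equivalence that covers all
non-injective factors with property $(\G)$. Let $M_1,\ldots,M_n$ and
$N_1,\ldots,N_m$ be such factors, and let each of $M_0$ and $N_0$ be $\C$,
the hyperfinite factor $R$, or a free group factor. If
\[
\theta\colon(M_0*M_1*\cdots*M_n)^\omega\to(N_0*N_1*\cdots*N_m)^\omega
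\]
is an isomorphism, then $n=m$ and, after renumbering, $\theta(M_i^\omega)$
is unitarily conjugate to $N_i^\omega$ for every $i\geq1$. We also obtain
$n=m$ when free factors $L\F_r\vt Z$, with $Z$ any type $\II$ factor, are
allowed in non-trivial free products (Theorem \ref{thm:tensor}). Thus each
of the sequences
\[
(L\F_2\vt R)^{*n},\qquad L\F_\infty*(L\F_\infty\vt R)^{*n},\qquad
(L\F_2\vt L\F_2)^{*n}\qquad(n\geq2)
\]
consists of pairwise elementarily inequivalent factors.

For an arbitrary non-prime non-injective $M_i$, and arbitrary type $\II$
factors in the other places, we prove that $\theta(M_i)$ is conjugate into
some $N_j^\omega$ (Theorem \ref{thm:emb}). We do not obtain $n=m$ in this
generality; see Remark \ref{rem:open}.

The following notion takes the place of injectivity.

\begin{defn}
Let $N$ be a type $\II$ factor. A subset of $N^\omega$ is
\emph{matricial} if it lies in $\prod_\omega B_k$ for some
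finite-dimensional subalgebras $B_k\subset N$. A von Neumann subalgebra
$\A\subset N^\omega$ is \emph{nowhere matricial} if $\A z$ is not
matricial for any non-zero projection $z\in\A'\cap N^\omega$.
If $N=\ast_{j\in J}N_j$, then a \emph{component} of $N^\omega$ is a
subalgebra $N_\bj=\prod_\omega N_{j_k}$, where $\bj=(j_k)$ is taken modulo
$\omega$. A component is \emph{essential} if it contains a separable
nowhere matricial subalgebra.
\end{defn}

For finite $J$, the components are just the algebras $N_j^\omega$.
In Section \ref{sec:frp} we extend Ozawa's conjugacy theorem
\cite[Theorem 3.3]{ozawa} to subalgebras of $N^\omega$. The idea of
propagating innerness along a deformation, using a factorial relative
commutant to avoid loss, is Peterson's \cite{peterson}. He gets each step
from property (T). We get it from Popa's spectral gap and doubling arguments
\cite{popamal}\cite{popaoz}, applied to commutants that may be abelian and
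non-separable. A second difficulty is that an isomorphism of ultrapowers
need not preserve matricial subalgebras. In Section \ref{sec:iso} we show
that the algebras we need do remain nowhere matricial.

\section{Conventions and Preliminaries}\label{sec:pre}
The algebras whose ultraproducts we form have separable predual and a
fixed faithful normal trace $\tau$. Subalgebras are von Neumann
subalgebras, unital unless another unit is named. Homomorphisms preserve
adjoints, but may be non-unital. We fix a countably incomplete ultrafilter
$\omega$; this is no restriction for elementary equivalence, since one can
take a further ultrapower. We write $\lim$ for the limit in $k$ along
$\omega$, and fix $\e_k>0$ with $\lim\e_k=0$. Elements of an ultraproduct
are written $x=(x_k)$, with unitaries lifted to unitaries and projections
to projections. In this section, $N$ is any type $\II$ factor. For
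$\A\subset N^\omega$ we put
\[
\A^c=\A'\cap N^\omega .
\]
Averaging over unitary groups shows that
$(\prod_\omega S_k)^c=\prod_\omega(S_k'\cap N)$ for subalgebras
$S_k\subset N$.

A \emph{matrix ultraproduct with unit} $z=(z_k)$ is an algebra
$\prod_\omega B_k$, where $B_k\cong\mathbb{M}_{n_k}(\C)$ is a unital
subfactor of $z_kNz_k$. A finite-dimensional subalgebra of a type $\II$
factor is $\e$-contained, in $\|\cdot\|_2$ on its unit ball, in a matrix
subfactor of every sufficiently large size. Hence a matricial algebra with
unit $z$ lies in a matrix ultraproduct with unit $z$, and the sizes $n_k$
can be taken in any prescribed infinite set.

\begin{lem}\label{lem:elem}
Let $\A\subset N^\omega$ be a subalgebra, $S_k\subset N$ be type $\II$
subfactors, and $A\subset\prod_\omega S_k$ be a separable subalgebra.
\begin{enumerate}
\item If $\A$ is nowhere matricial, then so are its unitary conjugates and
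all larger algebras. If $\A^{cc}$ is nowhere matricial, then so is $\A$.
\item The algebra $\prod_\omega S_k$ is nowhere matricial.
\item If the $S_k$ have property $(\G)$, then $A'\cap\prod_\omega S_k$ is
nowhere matricial.
\item If the $S_k$ are injective, then $A$ is matricial.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion of (1) is clear. If $z\in\A^c$ and $\A z$ lies in a
matrix ultraproduct $\BB$ with unit $z$, then
$\BB'\cap zN^\omega z\subset\A^c$. So $\A^{cc}z$ commutes with
$\BB'\cap zN^\omega z$, and hence lies in $\BB$.

Fix a generating sequence of $A$, and let $F_k\subset S_k$ consist of the
$k$-th coordinates of its first $\lfloor1/\e_k\rfloor$ terms. For (4),
hyperfiniteness \cite{connes} gives finite-dimensional algebras which
$\e_k$-contain $F_k$. For (2) and (3), let $\BB=\prod_\omega B_k$ with
$B_k\subset N$ finite-dimensional. Take $v_k$ far out in a weakly null
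sequence of unitaries of $S_k$, so that $\|E_{B_k}(v_k)\|_2\leq\e_k$.
In case (3) use a central sequence, so that $v_k$ also $\e_k$-commutes with
$F_k$. Then $v=(v_k)$ belongs to the algebra in question. If $z$ and $vz$
are in $\BB$, then $vz=E_{\BB}(v)z=0$, and so $z=0$.
\end{proof}

Let $(L,\Tr)$ be a semifinite von Neumann algebra containing $N$.
A \emph{density} in $L$ is a family $\rho=(\rho_k)$ in $L^1(L)_+$ such that
\[
\Tr(x\rho_k)=\tau(xa_k)\qquad(x\in N)
\]
for a bounded family $(a_k)$ in $N$. We call $a=(a_k)\in N^\omega$ its
\emph{marginal}, and say that $\rho$ is non-zero if $a\neq0$. Since
$\|x\rho_k\|_1\leq\|a_k\|\|x\|_2$ for $x\in N$, the number
$\lim\|[x_k,\rho_k]\|_1$ depends only on $(x_k)\in N^\omega$. If it
vanishes on $\A$, we say that $\rho$ is \emph{$\A$-invariant}. In that case
$a\in\A^c$.

A density \emph{over} a subalgebra $Z\subset N$ is a density in the basic
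construction $\ip{N,e_Z}$, with $\Tr(xe_Zy)=\tau(xy)$. One can then write
$\rho_k=\sum_l\zeta_le_Z\zeta_l^*$ with $\zeta_l\in L^2N$. For any such
expression $a_k=\sum_l\zeta_l\zeta_l^*$, and therefore
\begin{equation}\label{eq:bdd}
\zeta_l\in N\quad\text{and}\quad\rho_k\leq a_k .
\end{equation}

\begin{lem}\label{lem:vec}
Let $H_k$ be normal left $L$-modules, and let $\eta_k\in H_k$ satisfy
$\|x\eta_k\|\leq C\|x\|_2$ for $x\in N$. Suppose that for every
$u\in\U(\A)$ there are unitaries $V_k$ on $H_k$, commuting with $L$, such
that $\lim\|u_k\eta_k-V_k\eta_k\|=0$. Then
$\Tr(X\rho_k)=\ip{X\eta_k,\eta_k}$ defines an $\A$-invariant density whose
marginal has trace $\lim\|\eta_k\|^2$.
\end{lem}
\begin{proof}
We have $a_k\leq C^2$. The vectors $\eta_k$ and $V_k\eta_k$ define the same
functional on $L$, so
$\|u_k\rho_ku_k^*-\rho_k\|_1\leq2C\|u_k\eta_k-V_k\eta_k\|$.
\end{proof}

We need a uniform version of Connes' theorem that injectivity implies
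hyperfiniteness. For separable subfactors $\A$ and $Z=\C$, such a result is
due to Peterson \cite{peterson}. It is essential for us to allow
non-separable $\A$. Our proof follows the outline of Haagerup's
\cite{haagerup}, but builds the intertwiner from a circular element.

\begin{prop}\label{prp:connes}
Let $N=T\vt Z$, where $T$ is a type $\II$ factor and $Z$ is a finite
factor. Suppose that $\A\subset N^\omega$ has a non-zero invariant density
over $Z$. Then there are finite-dimensional subalgebras $B_k\subset T$, a
homomorphism $\p\colon\A\to\prod_\omega(B_k\otimes Z)$ and a non-zero
$y\in N^\omega$ such that $xy=y\p(x)$ for all $x\in\A$. If $Z=\C$, then
$\A z$ is matricial for some non-zero central projection $z$ of $\A^c$.
\end{prop}
\begin{proof}
We first normalize the density $\rho$. If $Z\neq\C$, scale it so that
$a_k\leq1/2$. If $Z=\C$, comparison of projections in the finite algebra
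$\A^c$ gives finitely many $b_l\in\A^c$ such that $z=\sum b_lab_l^*$ is a
non-zero central projection of $\A^c$. Passing to $\sum b_l\rho b_l^*$, we
may assume $a=z$. Multiplying $\rho_k$ on both sides by
$\min(1,a_k^{-1/2})$, we may also assume $a_k\leq1$. In either case, replace
$\rho_k$ by a step function of $\rho_k$ which lies below it and is within
$\e_k$ of it in $\|\cdot\|_1$. This preserves invariance, the bound on
$a_k$, and the marginal $a$.

Fix $k$ for the moment. We have a finite sum $\rho_k=\sum_r\lambda_re_r$
with $\lambda_r>0$ and increasing projections $e_r$ of finite trace. Put
$d_r=\lceil\Tr e_r\rceil$. Since $\ip{N,e_Z}$ is a factor, we can write
$e_r=\sum_{q=1}^{d_r}\zeta^r_qe_Z\zeta^{r*}_q$, where the $\zeta^r_qe_Z$
are partial isometries with orthogonal ranges. By \eqref{eq:bdd},
$\zeta^r_q\in N$. Moreover $\sum_r\lambda_rd_r\leq1$. Indeed, this sum equals
$\Tr\rho_k$ if $Z=\C$, and is at most $\Tr\rho_k+\|\rho_k\|$ otherwise. So
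$T$ contains mutually orthogonal systems of matrix units
$(f^r_{pq})_{p,q\leq d_r}$ with $\tau(f^r_{pp})=\lambda_r$. Let $B_k$ be
the unital algebra they generate.

Let $\nu$ be a free ultrafilter on $\mathbb N$. By Popa's theorem
\cite{popafree}, $T^\nu$ contains a Haar unitary free from $T$. Hence it
contains a circular element $s=(s_l)$ with $\|s\|_2=1$ which is $*$-free
from $T$. In $\hat N=W^*(T,s)\vt Z\subset N^\nu$, put
\[
c_k=\sum_{r,q}\zeta^r_q\,s\,f^r_{1q},\qquad
\p_k(x)=E_N(c_k^*xc_k),\qquad\psi_k(x)=E_N(c_kxc_k^*)
\]
for $x\in N$. Since $E_N(s^*xs)=E_N(sxs^*)=E_Z(x)$, we have
\[
\p_k(x)=\sum_{r,p,q}f^r_{pq}\,E_Z(\zeta^{r*}_px\zeta^r_q)\in B_k\otimes Z,
\qquad\psi_k(1)=a_k,
\]
and $\p_k(1)$ is a projection of trace $\Tr\rho_k$. The element $s$, and
hence $c_k$, is $N$-valued circular. By the free Wick formula \cite{shl},
the moments $m_n=E_N((c_kc_k^*)^n)$ and $m_n'=E_N((c_k^*c_k)^n)$ satisfy
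\begin{equation}\label{eq:wick}
m_n=\sum_{l=0}^{n-1}\psi_k(m_l')\,m_{n-1-l},\qquad
m_n'=\sum_{l=0}^{n-1}\p_k(m_l)\,m'_{n-1-l}.
\end{equation}
Thus their norms are at most the Catalan number $C_n\leq4^n$, and
$\|c_k\|\leq2$.

For $u\in\U(N)$, we compute
\begin{align*}
\|uc_k-c_k\p_k(u)\|_2^2&=\tau(\p_k(1))-\|\p_k(u)\|_2^2
=\tfrac12\sum_r\lambda_r\|ue_ru^*-e_r\|_{2,\Tr}^2\\
&\leq\|u\rho_k^{1/2}u^*-\rho_k^{1/2}\|_{2,\Tr}
\leq\|u\rho_ku^*-\rho_k\|_1^{1/2}.
\end{align*}
Here we used the Powers--St{\o}rmer inequality and Connes' inequality
\cite[\S1.2]{connes}
\[
\int_0^\infty\|1_{(t,\infty)}(g^2)-1_{(t,\infty)}(h^2)\|_{2,\Tr}^2\,dt
\leq\|g-h\|_{2,\Tr}\|g+h\|_{2,\Tr}\qquad(g,h\geq0).
\]
Put $c=(c_k)\in\hat N^\omega$, $\p=(\p_k)$ and $\psi=(\psi_k)$. Then
$xc=c\p(x)$ for all $x\in\A$. It follows that $\p$ is a homomorphism on
$\A$ and that $\psi(\p(x))=xa$. In particular,
\begin{equation}\label{eq:int}
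\psi(b)c=acb\qquad(b\in\p(\A)).
\end{equation}

We now replace $c$ by an element of $N^\omega$. For fixed $k$, let
$c_{k,l}\in N$ be defined like $c_k$ with $s_l$ in place of $s$. We claim that
\[
\lim_{l\to\nu}\|\psi_k(b)c_{k,l}-a_kc_{k,l}b\|_2^2
=\|\psi_k(b)c_k-a_kc_kb\|_2^2
\]
uniformly for $b$ in the unit ball of $B_k\otimes Z$. The left side expands
into finitely many traces of words in $s_l$, $s_l^*$, fixed elements of $N$,
and matrix entries of $b$, which are contractions in $Z$. If the fixed
elements are elementary tensors, such a trace splits into a factor
independent of $b$ and a bounded factor independent of $l$. The general
case follows by Kaplansky's density theorem.

Since $c_k\in N^\nu$ has a lift of norm at most $2$, we can therefore choose
$c_k'\in N$ with $\|c_k'\|\leq2$ so that replacing $c_k$ by $c_k'$ changes
each of the numbers
\[
\|\psi_k(b)c_k-a_kc_kb\|_2^2\quad(b\in B_k\otimes Z,\ \|b\|\leq1),\qquad
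\tau((a_kc_kc_k^*a_k)^n)\quad(n\leq1/\e_k)
\]
by at most $\e_k$. Then $c'=(c'_k)$ satisfies \eqref{eq:int}. So $y=ac'$
satisfies $xy=\psi(\p(x))c'=y\p(x)$ for $x\in\A$. Moreover $yy^*$ has the
same distribution as $acc^*a$. In particular $\|y\|_2^2=\tau(a^3)>0$.

Finally let $Z=\C$, so that $a=z$ and $c=zc$. Then $\p(z)=\p(1)$ and
$\psi(\p(1))=z$, and \eqref{eq:wick} gives $\tau((cc^*)^n)=C_n\tau(z)$ for
$n\geq1$. Thus $yy^*$ has the free Poisson law in $zN^\omega z$, which has
no atom at $0$. The partial isometry $w$ in the polar decomposition of $y$
therefore satisfies $ww^*=z$ and $xw=w\p(x)$. Also $w^*w\leq\p(1)$, with
equality because the traces agree. Extending $w$ to a unitary $\tilde w$,
we get $\A z=\tilde w\p(\A)\tilde w^*\subset\prod_\omega\tilde w_kB_k\tilde w_k^*$.
\end{proof}

We call an $S$-$T$ bimodule \emph{coarse} if it is contained in a multiple
of $L^2S\otimes L^2T$.

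\begin{cor}\label{cor:coarse}
Let $\A\subset N^\omega$ be a subalgebra.
\begin{enumerate}
\item $\A$ is nowhere matricial if and only if it has no non-zero invariant
density over $\C$. If $\A^c$ is a factor, then $\A$ is either matricial or
nowhere matricial.
\item A non-injective subfactor of $N$ is nowhere matricial in $N^\omega$.
\item Suppose that $\A\subset\prod_\omega S_k$ is nowhere matricial, where
$S_k\subset N$. Let $\eta_k$ be vectors in coarse $S_k$-$T_k$ bimodules
with $\|x\eta_k\|\leq C\|x\|_2$ for $x\in S_k$. If for every $u\in\U(\A)$
there are $u_k'\in\U(T_k)$ with $\lim\|u_k\eta_k-\eta_ku_k'\|=0$, then
$\lim\|\eta_k\|=0$.
\end{enumerate}
\end{cor}
\begin{proof}
Suppose that $z\in\A^c$ and that $\A z$ lies in a matrix ultraproduct
$\prod_\omega B_k$ with unit $z$. Let $\rho_k$ be $\tau(z_k)/\dim B_k$
times the projection of $L^2N$ onto $B_k$. It commutes with
$B_k+(1-z_k)N(1-z_k)$, so $\rho$ is an $\A$-invariant density, and its
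marginal is $z$. Together with Proposition \ref{prp:connes}, this
proves (1).

If a subfactor $S\subset N$ has a non-zero invariant density over $\C$, then
$X\mapsto\lim\Tr(X\rho_k)$ is a multiple of a hypertrace for $S$ on
$\B(L^2N)$. So $S$ is injective \cite{connes}, which proves (2).

For (3), view $\eta_k$ in a multiple of $L^2N\otimes L^2T_k$. The bound
extends to $x\in N$, because
$\|x\eta_k\|^2=\ip{E_{S_k}(x^*x)\eta_k,\eta_k}$. Now apply
Lemma \ref{lem:vec} and (1).
\end{proof}

\section{Ultrapower of a Free Product}\label{sec:frp}
An \emph{s-malleable deformation} of $N$, in the sense of Popa, consists of
a finite algebra $\tilde N\supset N$, a pointwise $\|\cdot\|_2$-continuous
one-parameter group $(\alpha_t)$ of trace preserving automorphisms of
$\tilde N$, and a trace preserving automorphism $\sigma$ with
$\sigma^2=\mathrm{id}$, $\sigma|_N=\mathrm{id}$ and
$\sigma\alpha_t=\alpha_{-t}\sigma$. Every family $t=(t_k)$ of real numbers
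gives an automorphism $\alpha_t=(\alpha_{t_k})$ of $\tilde N^\omega$.

Continuity is lost in the ultrapower, so the number of doubling steps
needed to reach $t=1$ is unbounded in $k$. We deal with this by making each
step turn an approximate conjugacy into an exact one. The passage from a
commutant to a larger algebra in the proof is in the spirit of
\cite{ipp}\cite{dhhs}.

\begin{prop}\label{prp:double}
Let $(\tilde N,\alpha,\sigma)$ be an s-malleable deformation of a type
$\II$ factor $N$. Let $\PP\subset N^\omega$ be a subalgebra such that
$\PP^c$ is a factor, and let $A_0\subset\PP$ be separable. Suppose that
\[
A_0'\cap\tilde N^\omega\subset N^\omega\quad\text{and}\quad
(A^c)'\cap\tilde N^\omega\subset N^\omega
\]
for every separable $A$ with $A_0\subset A\subset\PP$. Then there is
$w\in\U(\tilde N^\omega)$ such that $xw=w\alpha_1(x)$ for all $x\in\PP$.
\end{prop}
\begin{proof}
Let $\PP_1$ be the union of the algebras $A^{cc}$ over all such $A$. Every
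sequence in $\PP_1$ lies in a single $A^{cc}$, so $\PP_1$ is a von Neumann
algebra. Since $\PP\subset\PP_1\subset\PP^{cc}$, its center lies in
$\PP^c\cap\PP^{cc}=\C1$.

By the first hypothesis and a diagonal argument, there are a finite set
$F\subset\U(A_0)$ and $\delta>0$ such that every contraction
$y\in\tilde N^\omega$ satisfies
\begin{equation}\label{eq:gap}
\max_{u\in F}\|[u,y]\|_2\leq2\delta\quad\Longrightarrow\quad
\|y-E_{N^\omega}(y)\|_2\leq1/4 .
\end{equation}

\emph{Claim.} Let $t=(t_k)$. If
$\max_{u\in F}\|w\alpha_t(u)w^*-u\|_2\leq\delta$ for some
$w\in\U(\tilde N^\omega)$, then there is $w'\in\U(\tilde N^\omega)$ with
$w'\alpha_{4t}(x)w'^*=x$ for all $x\in\PP_1$.

For $v\in\U(A_0^c)$, the element $w\alpha_t(v)w^*$ commutes with
$w\alpha_t(F)w^*$. By \eqref{eq:gap}, it is within $1/2$ of its image
$\sigma(w)\alpha_{-t}(v)\sigma(w)^*$ under $\sigma$. With
$w_1=\alpha_t(\sigma(w)^*w)$, this reads
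\[
\|v^*w_1\alpha_{2t}(v)-w_1\|_2\leq1/2\qquad(v\in\U(A_0^c)).
\]
The element of least $\|\cdot\|_2$-norm in the closed convex hull of the
$v^*w_1\alpha_{2t}(v)$ is therefore non-zero. Its polar decomposition gives
a non-zero partial isometry $y\in\tilde N^\omega$ with
$vy=y\alpha_{2t}(v)$ for $v\in A_0^c$. The projection
$p=\alpha_{-2t}(y^*y)$ commutes with $A_0^c$, so $p\in A_0^{cc}\subset\PP_1$
by the second hypothesis.

If $x\in A^{cc}$, then $y\alpha_{2t}(x)y^*$ commutes with
$A^c\subset A_0^c$. Hence it lies in $N^\omega$ and is fixed by $\sigma$.
Thus
\[
y\alpha_{2t}(x)y^*=\sigma(y)\alpha_{-2t}(x)\sigma(y)^*\qquad(x\in\PP_1).
\]
Since $\sigma(y)^*\sigma(y)=\alpha_{-2t}(p)$, the element
$y_1=\alpha_{2t}(\sigma(y)^*y)$ satisfies $y_1\alpha_{4t}(x)y_1^*=pxp$ for
$x\in\PP_1$. As $\PP_1$ is a factor, it contains finitely many partial
isometries $v_l$ with $v_l^*v_l\leq p$ and $\sum v_lv_l^*=1$. Then
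$w'=\sum v_ly_1\alpha_{4t}(v_l^*)$ satisfies $w'\alpha_{4t}(x)w'^*=x$ for
$x\in\PP_1$. Taking $x=1$ shows that $w'$ is unitary, and the claim follows.

Fix lifts of the elements of $F$, and for real $t$ put
\[
d_k(t)=\inf_{w\in\U(\tilde N)}\max_{u\in F}\|w\alpha_t(u_k)w^*-u_k\|_2 .
\]
For each $k$ we have $d_k(t)\to0$ as $t\to0$. Let $n_k\geq1$ be the least
integer with $d_k(4^{-n_k})<\delta$. The claim applies to $t_k=4^{-n_k}$
and gives $\lim d_k(4t_k)=0$. By minimality, $n_k=1$ for $\omega$-almost
all $k$. Hence $\alpha_{4t}=\alpha_1$, and $w'$ is the required unitary.
\end{proof}

In the rest of this section, the type $\II$ factor $N=\ast_{j\in J}N_j$ is
a free product of at most countably many finite factors. The description
of $L^2N$ by reduced words shows that $L^2N\ominus L^2N_j$ is a coarse
$N_j$-$N_j$ bimodule, and that $L^2N$ is a coarse $N_i$-$N_j$ bimodule for
$i\neq j$. This gives the following substitute for the control of
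normalizers in a free product (cf.\ \cite[Theorem 1.1]{ipp} and
\cite[Section 6]{peterson}).

\begin{lem}\label{lem:mal}
Let $\A\subset N_\bi$ be nowhere matricial, let $\p\colon\A\to N_\bj$ be a
homomorphism, and let $y\in N^\omega$ be non-zero with $xy=y\p(x)$ for all
$x\in\A$. Then $\bi=\bj$ and $y\in N_\bi$. In particular,
$\A^c\subset N_\bi$.
\end{lem}
\begin{proof}
For $u\in\U(\A)$, the unitary $u'=\p(u)+1-\p(1)\in N_\bj$ satisfies
$uy=yu'$. Apply Corollary \ref{cor:coarse}(3) to $\eta_k=y_k$ if
$\bi\neq\bj$, and to $\eta_k=y_k-E_{N_{i_k}}(y_k)$ if $\bi=\bj$.
\end{proof}

We use the deformation of Ioana, Peterson and Popa \cite{ipp}. Let
$\tilde N=N*L\F_J$, where $\F_J$ is the free group on generators $g_j$,
$j\in J$. Write $g_j=\exp(ih_j)$ with $-\pi\leq h_j\leq\pi$. The
automorphism $\alpha_t$ acts as $\Ad\exp(ith_j)$ on $N_j*W^*(g_j)$, and
$\sigma$ fixes $N$ and inverts each $g_j$. Put $J_o=J\sqcup\{o\}$,
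$N_o=\C$ and $e_j=e_{N_j}$. We embed $N$ diagonally in
\[
L=\bigoplus_{j\in J_o}\ip{N,e_j}.
\]

\begin{lem}\label{lem:rep}
The left action of $N$ on $L^2\tilde N$ extends to a normal action of $L$
which commutes with the right action of $\alpha_1(N)$.
\end{lem}
\begin{proof}
The space $L^2\tilde N$ is spanned by reduced words in the \emph{group
letters} $g_j^{\pm1}$ and the elements of $N\ominus\C$. Here reduced means
that no two elements of $N\ominus\C$ are adjacent, and no group letter is
adjacent to its inverse. For $j\in J$, let $W_j$ be the closed span of the
words beginning with $g_j^{-1}$. Let $W_o$ be the closed span of $1$ and
the words beginning with some $g_j$. Then
$L^2\tilde N=\bigoplus_{j\in J_o}L^2N\otimes W_j$, and we let $(X_j)\in L$
act as $\bigoplus X_j\otimes1$. The algebra $L$ is generated by $N$ and the
$e_j$, and $e_j$ acts as the projection onto $H_j=L^2N_j\otimes W_j$. So it
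suffices to show that $\gamma g_ixg_i^{-1}\in H_j$ for every reduced word
$\gamma\in H_j$, every $i\in J$ and every $x\in N_i\ominus\C$.

If $\gamma$ does not end with $g_i^{-1}$, the product is reduced and lies
in $H_j$. If $\gamma=x'g_i^{-1}$ with $x'\in N$, then $j=i$ and
$x'\in N_i$, and the product is $x'xg_i^{-1}\in H_i$. Otherwise
$\gamma=\gamma'x'g_i^{-1}$, where $x'\in N$ and $\gamma'\in H_j$ ends with
a group letter. The product is then
\[
\gamma'\bigl(x'x-\tau(x'x)\bigr)g_i^{-1}+\tau(x'x)\gamma'g_i^{-1}.
\]
Both terms agree with $\gamma$ up to and including its first group letter,
unless $g_i$ is the only group letter of $\gamma'$. In that case $j=o$ and
$\gamma'=g_i$, so the second term is a scalar and both terms lie in $H_o$.
\end{proof}

\begin{thm}\label{thm:frp}
Let $\PP\subset N^\omega$ be a subalgebra such that $\PP^c$ is a factor.
Suppose that some separable subalgebra of $\PP$ is nowhere matricial, and
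that $A^c$ is nowhere matricial for every separable $A\subset\PP$. Then
$\PP\vee\PP^c$ is unitarily conjugate into an essential component of
$N^\omega$.
\end{thm}
\begin{proof}
The $N$-$N$ bimodule $L^2\tilde N\ominus L^2N$ is coarse. By
Corollary \ref{cor:coarse}(3), we have $\A'\cap\tilde N^\omega\subset
N^\omega$ for every nowhere matricial $\A$. So Proposition \ref{prp:double}
gives a unitary $w\in\tilde N^\omega$ with $xw=w\alpha_1(x)$ for $x\in\PP$.
By Lemmas \ref{lem:rep} and \ref{lem:vec}, the vectors $w_k$ define a
$\PP$-invariant density $\rho$ in $L$ with $a_k=1$. Put
$\xi_k=\rho_k^{1/2}\in L^2(L)$. The Powers--St{\o}rmer inequality gives
$\lim\|[x_k,\xi_k]\|=0$ for $x\in\PP$.

We first show that $\rho_k$ concentrates on one summand of $L$. For a family
$X=(X_k)$ of subsets of $J_o$, let $\xi_k^X$ be the part of $\xi_k$ in the
summands indexed by $X_k$. Its square is a $\PP$-invariant density, with
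marginal $a^X\in\PP^c$ and $a^X_k\leq1$. Let $Y_k=J_o\setminus X_k$ and
$b\in\U(\PP^c)$, and consider the relative tensor products
$\eta_k=\xi^X_k\otimes_Nb_k\xi^Y_k$. They satisfy
\[
\|x\eta_k\|\leq\|x\|_2,\qquad
\|[x,\eta_k]\|\leq\|[x,\xi_k^X]\|+\|[x,b_k\xi_k^Y]\|\qquad(x\in N),
\]
and $\lim\|\eta_k\|^2=\tau(a^Xba^Yb^*)$. The $N$-$N$ bimodule
\begin{equation}\label{eq:fus}
L^2\ip{N,e_i}\otimes_NL^2\ip{N,e_j}
=L^2N\otimes_{N_i}L^2N\otimes_{N_j}L^2N
\end{equation}
is coarse for $i\neq j$. Hence $\tau(a^Xba^Yb^*)=0$ by
Corollary \ref{cor:coarse}(3). Averaging over $b$ in the factor $\PP^c$
gives $\tau(a^X)\tau(a^Y)=0$. So $\tau(a^X)\in\{0,1\}$ for every $X$.

Let $j_k$ index a summand in which $\rho_k$ has the largest trace. If these
traces tended to $0$, we could choose $X$ with $\tau(a^X)=1/2$. So they
tend to $1$. Discarding the other summands, we may assume that $\rho_k$
lies in the summand $\ip{N,e}$, where $e=e_{j_k}$, with $a_k\leq1$ and $a=1$.
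If $N_{j_k}$ is finite-dimensional, then $L^2\ip{N,e}$ is coarse. By
Corollary \ref{cor:coarse}(3) applied to $\xi_k$, the factor $N_{j_k}$ is
therefore of type $\II$ for $\omega$-almost all $k$.

Next we show that $\rho_k$ is close to a projection. Note that
$\rho_k\leq1$ by \eqref{eq:bdd}. For $i=j=j_k$, split the middle term of
\eqref{eq:fus} as $L^2N_j\oplus(L^2N\ominus L^2N_j)$. This decomposes
\eqref{eq:fus} into $L^2\ip{N,e}$ and a coarse bimodule. The projection
onto the first summand sends $xey\otimes_Nx'ey'$ to the product
$xeyx'ey'$. By continuity in each variable in turn, it sends
$\xi_k\otimes_N\xi_k$ to $\rho_k$. The coarse part of $\xi_k\otimes_N\xi_k$
tends to zero by Corollary \ref{cor:coarse}(3). Thus
\[
\lim\Tr(\rho_k^2)=\lim\|\xi_k\otimes_N\xi_k\|^2=\tau(a^2)=1=\lim\Tr(\rho_k).
\]
Consequently
$\|\rho_k-1_{[1/2,1]}(\rho_k)\|_1\leq2\Tr(\rho_k-\rho_k^2)\to0$. Since
$\ip{N,e}$ is a type II factor, we can adjust the trace and find
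projections $p_k$ equivalent to $e$ with $\lim\|\rho_k-p_k\|_1=0$.

Write $p_k=\zeta_ke\zeta_k^*$ with $\zeta_k\in L^2N$, and
$\zeta_k=|\zeta_k^*|u_k$ with $u_k\in\U(N)$. Restricting the functionals
$\Tr(\,\cdot\,p_k)$ and $\Tr(\,\cdot\,\rho_k)$ to $N$, we get
$\lim\|\zeta_k\zeta_k^*-1\|_1=0$. Hence $\lim\|\zeta_k-u_k\|_2=0$ and
$\lim\|\rho_k-u_keu_k^*\|_1=0$. Put $u=(u_k)$. For every unitary
$v\in u^*\PP u$, invariance of $\rho$ now gives
\[
\lim\|E_{N_{j_k}}(v_k)\|_2^2=\lim\Tr(v_kev_k^*e)=1 .
\]
So $u^*\PP u\subset N_\bj$, and this component is essential. By
Lemma \ref{lem:mal}, it also contains $u^*\PP^cu$.
\end{proof}

For separable subalgebras, the theorem takes the form of a trichotomy.

\begin{cor}
Let $A\subset N^\omega$ be a separable subalgebra such that $A^c$ is a
factor. Then $A$ is matricial, or $A^c$ is matricial, or $A\vee A^c$ is
unitarily conjugate into a component of $N^\omega$.
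\end{cor}
\begin{proof}
The algebra $A^{cc}$ has the same center as $A^c$. If neither $A$ nor $A^c$
is matricial, then both are nowhere matricial by
Corollary \ref{cor:coarse}(1), and Theorem \ref{thm:frp} applies.
\end{proof}

Theorem \ref{thm:frp} contains the conjugacy theorem of \cite{ozawa}.
Indeed, let $Q\subset N$ be a type $\II$ subfactor such that $P=Q'\cap N$
is a non-injective factor. The theorem applies to $\PP=P^\omega$, whose
commutant is the factor $(P'\cap N)^\omega\supset Q^\omega$. So
$u^*Q^\omega u\subset N_\bj$ for a unitary $u$. For some $k$ we must then
have $\|E_{N_{j_k}}(u_k^*vu_k)\|_2\geq1/2$ for all $v\in\U(Q)$. By Popa's
criterion \cite{popamal}, this yields the $Q$-$N_{j_k}$ bimodule of finite
right dimension from which the conjugating unitary is built in
\cite[Theorem 3.3]{ozawa}.

\section{Isomorphism of Ultrapowers}\label{sec:iso}
Let $M=\ast_{i\in I}M_i$ and $N=\ast_{j\in J}N_j$ be free products of type
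$\II$ factors, where $I$ and $J$ are at most countable and have at least two
elements. We suppose that $M^\omega$ and $N^\omega$ are isomorphic, and
identify them by any isomorphism. It preserves the trace, since both are
factors. The common algebra now carries two notions of matricial subset,
which we call $M$-matricial and $N$-matricial. Every statement below also
holds with the roles of $M$ and $N$ exchanged.

The use of property (T) representations in the next lemma goes back to an
observation of Popa on matrix ultraproducts (see \cite{peterson}).

\begin{lem}\label{lem:irr}
Every $N$-matricial algebra with unit $z\neq0$ lies in an $N$-matrix
ultraproduct $\BB$ with unit $z$ such that
$\BB\cup(\BB'\cap zN^\omega z)$ contains a finite set $F$ with
$F'\cap zN^\omega z=\C z$.
\end{lem}
\begin{proof}
The group $\mathrm{SL}_3(\mathbb Z)$ has finite-dimensional irreducible
unitary representations of arbitrarily large dimension. So we may take
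$\BB=\prod_\omega B_k$, where $B_k$ has size $n_k\geq2$ and is spanned by
such a representation $\pi_k$. Put $D_k=B_k'\cap z_kNz_k$. By property (T)
\cite{bhv}, there are a finite set $\Sigma$ and a constant $\kappa$,
independent of $k$, with
\[
\|x-E_{D_k}(x)\|_2\leq\kappa\max_{g\in\Sigma}\|[\pi_k(g),x]\|_2
\qquad(x\in z_kNz_k).
\]
The factor $D_k$ is the compression $N^{t_k}$ with
$t_k=\tau(z_k)/n_k\leq1/2$. Dykema and R\u adulescu \cite{dr} proved that
$(S*T)^t\cong S^t*T^t*L\F_{t^{-2}-1}$ for type $\II$ factors $S,T$ and
$0<t\leq1/2$. Hence $D_k$ is a free product of two type $\II$ factors. By
Barnett's inequality \cite{barnett}, any such free product contains three
unitaries $v^1_k,v^2_k,v^3_k$ with
$\|x-\tau(x)\|_2\leq14\max_l\|[v^l_k,x]\|_2$ for all its elements $x$, with
respect to its own normalized trace. Let $F$ consist of the elements
$(\pi_k(g))_k$, $g\in\Sigma$, and $(v_k^l)_k$, $l=1,2,3$.
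\end{proof}

\begin{prop}\label{prp:transfer}
Let $M_\bi$ be a component of $M^\omega$.
\begin{enumerate}
\item If the $M_{i_k}$ have property $(\G)$, then every nowhere
$M$-matricial subalgebra $\A\subset M_\bi$ is nowhere $N$-matricial.
\item If $M_{i_k}=P_k\vt Q_k$ with type $\II$ factors $P_k$ and $Q_k$, then
$\A=\prod_\omega P_k$ is nowhere $N$-matricial.
\end{enumerate}
\end{prop}
\begin{proof}
In both cases $\A$ is nowhere $M$-matricial, so $\A^c\subset M_\bi$ by
Lemma \ref{lem:mal}. Suppose that $\A z$ is $N$-matricial for a non-zero
projection $z\in\A^c$. We claim that every $N$-matrix ultraproduct
$\CC\supset\A z$ with unit $z$ satisfies
\begin{equation}\label{eq:abs}
\CC\cup(\CC'\cap zN^\omega z)\subset M_\bi .
\end{equation}
First, $\CC'\cap zN^\omega z\subset\A^c\subset M_\bi$. Next, a matrix
subfactor of a type $\II$ factor is unitarily conjugate into its relative
commutant. So there is $w\in\U(zN^\omega z)$ with
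$w\CC w^*\subset\CC'\cap zN^\omega z$. The conjugate of $\A$ by $w+1-z$ is
nowhere $M$-matricial, lies in $M_\bi$, and commutes with $\CC$. By
Lemma \ref{lem:mal} we get $\CC\subset M_\bi$, which proves \eqref{eq:abs}.

(1) Take $\BB\supset\A z$ and $F$ as in Lemma \ref{lem:irr}. By
\eqref{eq:abs}, the separable algebra $A=W^*(F,z)$ lies in $M_\bi$. But
$(A'\cap M_\bi)z=\C z$, which contradicts Lemma \ref{lem:elem}(3).

(2) Take an $N$-matrix ultraproduct $\prod_\omega B_k\supset\A z$ with unit
$z$. Adjoin to each $B_k$ a commuting copy of itself in $z_kNz_k$, and let
$\CC$ be the resulting matrix ultraproduct. It contains a unitary $w$ of
$zN^\omega z$ which exchanges the two copies. By \eqref{eq:abs},
$w\in M_\bi$, and
\[
w\A w^*\subset\A^c=\textstyle\prod_\omega Q_k .
\]
Write $w=(w_k)$ with $w_k\in P_k\vt Q_k$. For fixed $k$, we have
$\|E_{Q_k}(w_kvw_k^*)\|_2\to0$ when $v\in\U(P_k)$ tends weakly to zero. This
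is seen by approximating $w_k$ with sums of elementary tensors. Hence there
is $v\in\U(\A)$ such that $wvw^*$ is orthogonal to $\prod_\omega Q_k$, and
so $wvw^*=0$. This is impossible, since $\|wvw^*\|_2=\|z\|_2$.
\end{proof}

We can now locate the free factors of $M$ with no hypothesis on the $N_j$.

\begin{thm}\label{thm:emb}
The following algebras are unitarily conjugate into essential components
of $N^\omega$.
\begin{enumerate}
\item Every essential component $M_\bi$ of $M^\omega$ such that the
$M_{i_k}$ have property $(\G)$.
\item The algebra $P^\omega\vee Q^\omega$, whenever $M_i=P\vt Q$ with
type $\II$ factors $P,Q$ and $M_i$ does not have property $(\G)$.
\end{enumerate}
In particular, every non-injective $M_i$ which is non-prime or has
property $(\G)$ is unitarily conjugate into a component of $N^\omega$.
\end{thm}
\begin{proof}
We verify the hypotheses of Theorem \ref{thm:frp}.

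(1) Let $\PP=M_\bi$. Then $\PP^c=\C1$ by Lemma \ref{lem:mal}. Some
separable subalgebra of $\PP$ is nowhere $M$-matricial. By
Lemma \ref{lem:elem}(3), so is $A'\cap\PP$ for every separable
$A\subset\PP$. All these algebras are nowhere $N$-matricial by
Proposition \ref{prp:transfer}(1).

(2) Neither $P$ nor $Q$ has property $(\G)$, so both are non-injective. By
Corollary \ref{cor:coarse}(2) and Lemma \ref{lem:mal}, $P^c$ and $Q^c$ lie
in $M_i^\omega$. By \cite[Theorem 2.1]{connes}, the conjugation action of
$\U(P)$ on $L^2P\ominus\C$ has a spectral gap, and likewise for $Q$. It
follows that
\begin{equation}\label{eq:comm}
P^c=Q^\omega\quad\text{and}\quad Q^c=P^\omega .
\end{equation}
Let $\PP=P^\omega$. Then $\PP^c=Q^\omega$ is a factor. Both $\PP^c$ and
$\PP=P^{cc}$ are nowhere $N$-matricial by Proposition \ref{prp:transfer}(2).
By Lemma \ref{lem:elem}(1), so are $P$ and all $A^c$ with $A\subset\PP$.

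For the last assertion, note that $M_i^\omega$ is essential when $M_i$ is
non-injective, by Corollary \ref{cor:coarse}(2).
\end{proof}

As for groups, comparing the embeddings in the two directions gives
uniqueness of the decomposition.

\begin{thm}\label{thm:main}
Suppose that every $M_i$ has property $(\G)$, and that every $N_j$ has
property $(\G)$ or is non-prime. Then every $N_j$ has property $(\G)$, and
unitary conjugacy defines a bijection between the essential components of
$M^\omega$ and those of $N^\omega$. In particular, $M$ and $N$ have the same
number of non-injective free factors in $\{0,1,\ldots,\infty\}$.
\end{thm}
\begin{proof}
Suppose that $N_j=P\vt Q$ does not have property $(\G)$. By
Theorem \ref{thm:emb}(2), it is conjugate into a component of $M^\omega$.
But $N_j^c=\C1$ by \eqref{eq:comm}, contradicting Lemma \ref{lem:elem}(3).

Let $M_\bi$ be essential. Two applications of Theorem \ref{thm:emb}(1) give
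essential components $N_\bj$, $M_{\bi'}$ and unitaries $u,v$ with
\[
v^*u^*M_\bi uv\subset v^*N_\bj v\subset M_{\bi'} .
\]
By Lemma \ref{lem:mal}, $\bi'=\bi$ and $uv\in M_\bi$. Both inclusions are
thus equalities, and $u^*M_\bi u=N_\bj$. By symmetry, every essential
component of $N^\omega$ arises in this way. Distinct essential components
on one side are not conjugate, again by Lemma \ref{lem:mal}. This gives the
bijection.

Each non-injective $M_i$ gives an essential component $M_i^\omega$. If there
are only finitely many such $i$, then there are no other essential
components, by Lemma \ref{lem:elem}(4). The same holds for $N$, and the last
assertion follows.
\end{proof}

\begin{cor}\label{cor:main}
Let $M_1,\ldots,M_n$ and $N_1,\ldots,N_m$, with $n,m\geq1$, be
non-injective type $\II$ factors with property $(\G)$. Let each of $M_0$ and
$N_0$ be $\C$, $R$, or $L\F_r$ with $r\in\{2,3,\ldots,\infty\}$. If $\theta$
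is an isomorphism of $(M_0*\cdots*M_n)^\omega$ onto
$(N_0*\cdots*N_m)^\omega$, then $n=m$ and, after renumbering,
$\theta(M_i^\omega)$ is unitarily conjugate to $N_i^\omega$ for every
$i\geq1$. In particular, $M_i$ and $N_i$ are elementarily equivalent.
\end{cor}
\begin{proof}
The factor $L\F_r$ is a free product of $r$ copies of $R$ \cite{dykema}, and
$R$ has property $(\G)$. So Theorem \ref{thm:main} applies unless one side
is a single factor with property $(\G)$. In that case every finite subset
of the ultrapower has non-trivial commutant. By Barnett's inequality, the
other side is a single factor as well, and there is nothing to prove.
\end{proof}

Without property $(\G)$, Theorem \ref{thm:emb} controls only part of
$M_i^\omega$. This is still enough to count the free factors when they have
a free group factor as a tensor factor.

\begin{thm}\label{thm:tensor}
Suppose that the non-injective free factors of $M$ and $N$ are
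$M_1,\ldots,M_n$ and $N_1,\ldots,N_m$. Suppose that each of these $M_i$ has
property $(\G)$ or is non-prime, and that each of these $N_j$ has property
$(\G)$ or is of the form $L\F_r\vt Z$, with $r\in\{2,3,\ldots,\infty\}$ and
$Z$ a type $\II$ factor. Then $n\leq m$. If the $M_i$ satisfy the same
condition as the $N_j$, then $n=m$.
\end{thm}
\begin{proof}
For each $j\leq m$ such that $N_j$ does not have property $(\G)$, fix a
decomposition $N_j=T\vt Z$ with $T=L\F_r$. By Theorem \ref{thm:emb}, for
every $j\leq m$ there are $\imath(j)\leq n$ and a unitary $v_j$ such that
$M_{\imath(j)}^\omega$ contains $v_j^*N_j^\omega v_j$ if $N_j$ has property
$(\G)$, and contains $v_j^*T^\omega v_j$ otherwise. It suffices to show that
$\imath$ is surjective.

Fix $i\leq n$. If $M_i$ has property $(\G)$, put $A_0=M_i$. Otherwise write
$M_i=P\vt Q$ and put $A_0=P$. Let $\PP=A_0^\omega\subset M^\omega$. By the
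proof of Theorem \ref{thm:emb}, $\PP^c$ is a factor, and for every
separable $A$ with $A_0\subset A\subset\PP$, the algebras $A$ and $A^c$ lie
in $M_i^\omega$ and are nowhere matricial in both senses. Moreover,
$u^*\PP u\subset N_j^\omega$ for some unitary $u$ and some $j\leq m$. We show
that $\imath(j)=i$. If $N_j$ has property $(\G)$, this is
Lemma \ref{lem:mal} applied to $uv_j$. So let $N_j=T\vt Z$.

We use the deformation of $T$ from \cite{popaoz}. Here $\tilde T=T*T$ is
generated by two free semicircular systems, $\alpha_t$ rotates the first
towards the second by the angle $\pi t/2$, and $\sigma$ changes the sign of
the second. Tensoring with $Z$ gives an s-malleable deformation
$\tilde N_j=\tilde T\vt Z$ of $N_j$. The bimodule
$L^2\tilde N_j\ominus L^2N_j$ is a multiple of $L^2N_j\otimes_ZL^2N_j$. So
is $L^2\tilde N_j$ with the right action twisted by $\alpha_1$.

Consider Proposition \ref{prp:double} for $u^*\PP u\subset N_j^\omega$. By
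Lemma \ref{lem:mal}, the commutants of $u^*\PP u$ and $u^*Au$ in
$N_j^\omega$ agree with those in $N^\omega$. Either one of the two
displayed hypotheses of the proposition fails, or its conclusion holds. In
each case, Lemma \ref{lem:vec} gives a non-zero density in $\ip{N_j,e_Z}$
which is invariant under $u^*\A u$, where $\A$ is $A_0$ or one of the $A^c$.
By Proposition \ref{prp:connes}, there are $y\neq0$ and a homomorphism
\[
\p\colon\A\to\EE=\textstyle\prod_\omega(B_k\otimes Z)
\quad\text{with}\quad x(uy)=(uy)\p(x)\quad(x\in\A).
\]
We may assume that the $B_k$ are matrix subfactors of $T$. Indeed, replacing
$B_k$ by a matrix subfactor which $(\e_k/\dim B_k)$-contains its matrix
units only enlarges $\EE$.

Now $N_j=(B_k'\cap T)\vt(B_k\otimes Z)$. By
Proposition \ref{prp:transfer}(2), the algebra
$\DD=\prod_\omega(B_k'\cap T)\subset T^\omega$ is nowhere $M$-matricial.
It commutes with $\EE$, and $v_j^*\DD v_j\subset M_{\imath(j)}^\omega$. So
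$v_j^*\EE v_j\subset M_{\imath(j)}^\omega$ by Lemma \ref{lem:mal}. Thus
$uyv_j$ intertwines the nowhere $M$-matricial algebra
$\A\subset M_i^\omega$ into $M_{\imath(j)}^\omega$. One more application of
Lemma \ref{lem:mal} gives $\imath(j)=i$.
\end{proof}

\begin{rem}\label{rem:open}
In view of the announced isomorphism $L\F_2\cong L\F_3$ \cite{openai}, which
is not used above, the injective free factors cannot be counted even up to
isomorphism.

The complete first-order analogue of \cite[Corollary 3.5]{ozawa} would be
Corollary \ref{cor:main} for arbitrary non-prime non-injective $M_i$ and
$N_j$, and arbitrary semisolid $M_0$ and $N_0$. We have neither proved nor
disproved it. By Theorem \ref{thm:emb}, two questions remain. The first is
whether, for full factors $P$ and $Q$, the unitary which conjugates
$P^\omega\vee Q^\omega$ into a component does the same for all of
$(P\vt Q)^\omega$. The second is whether that component can be the
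ultrapower of a semisolid free factor.
\end{rem}

\end{document}
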